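\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bC}{\mathbf C}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[]{Harmonic Spinors and Stability for Abelian Yang--Mills--Higgs Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
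We show that, in every ambient dimension, the second variation of the Abelian Yang--Mills--Higgs energy at critical coupling is controlled by a Dirac operator. The control is an exact identity whose remainder vanishes only on holomorphic vortices. Together with an estimate for the K\"ahler excess, it extends the Gibbons property from planes to arbitrary complex cones for stable solutions in $\R^5$ and $\R^6$. The cone may be singular and may carry any multiplicities. Passing to the limit with the Allard theorem of Nguyen--Wang, we obtain a spectral constraint on regular area-minimising cones of codimension two: in $\R^5$, the Dirac operator of the link has no eigenvalue in $(-\frac12,\frac12)$. We also bound the Morse index of non-holomorphic critical points on flat tori from below by a fixed multiple of the Riemann--Roch number.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

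This paper concerns stable critical points of the Abelian Yang--Mills--Higgs (YMH) energy
\begin{align}\label{Energy}
E_\e(u,A)=\int\left(|\nabla^Au|^2+\e^2|F_A|^2+\frac{(1-|u|^2)^2}{4\e^2}\right)
\end{align}
on flat spaces of dimension $n+2$. Here $u$ is a section of a Hermitian line bundle and $\nabla^A=d-\imath A$ is a unitary connection with curvature $F_A$. Our purpose is to obtain rigidity from stability above ambient dimension four, where logarithmic cutoffs alone no longer suffice.

For the Allen--Cahn equation, the model in codimension one, the regularity of limit interfaces is closely tied to the classification of stable entire solutions. The expected solutions are planar, and in $\R^3$ this was recently proved with no energy assumption \cite{CFFFS,LLWWWW}. The geometric counterpart is the classification of stable minimal cones by Simons \cite{Simons}.

In codimension two, Pigati--Stern \cite{PS} showed that critical points of \eqref{Energy} concentrate on stationary integral $n$-varifolds, and Parise--Pigati--Stern \cite{PPS} proved $\Gamma$-convergence to the area. At multiplicity one the picture is now complete. Building on the excess decay of De Philippis--Halavati--Pigati \cite{DHP}, Nguyen--Wang \cite{NW} proved the Gibbons conjecture in all dimensions and an Allard theorem with uniform $C^{2,\alpha}$ estimates.

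At higher density there are many non-planar stable solutions. We call $(u,A)$ a \emph{vortex} if, for some constant orthogonal complex structure $J$, it solves the equations of Bradlow \cite{Bradlow},
\begin{align}\label{Vortex}
\bar\partial_Au=0,\qquad F_A^{0,2}=0,\qquad \e^2\Lambda F_A=\tfrac12(1-|u|^2).
\end{align}
In odd dimensions we first add a dummy variable. The nodal set of a vortex is a complex hypersurface. Badran \cite{Badran} proved that stable solutions in $\R^4$ with quadratic energy growth are vortices, in analogy with Micallef's theorem for minimal surfaces \cite{Micallef}; see \cite{LiWang,Complete} for recent extensions of the latter. Badran--Guaraco--Halavati \cite{BGH} used the same variations to show that stable limits in three-manifolds are unions of geodesics.

Our first result concerns dimensions five and six. By a \emph{complex cone} $X$ we mean the zero set of a nonconstant homogeneous polynomial on $\C^3=\R^6$, or on the first factor of $\C^2\times\R=\R^5$. Suppose that $|u|$ is bounded below outside a sublinear neighbourhood of $X$. Then $u$ has the same winding number on all sufficiently large circles about the origin in any complex line not contained in $X$. We call its absolute value the \emph{degree} of $u$.

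\begin{theorem}[Gibbons property of complex cones]\label{Gibbons}
Let $n\in\{3,4\}$, let $X\subset\R^{n+2}$ be a complex cone, and let $(u,A)$ be a stable entire critical point of $E_1$. Suppose that, for some $b\in(0,1)$ and $K>0$,
\begin{align}\label{Confinement}
\dist(x,X)\leq K(1+|x|)^{\frac{4-n}{2}}\qquad\text{whenever }|u(x)|\leq1-b,
\end{align}
and that
\begin{align}\label{Density}
\lim_{R\to\infty}\frac{E_1(u,A;B_R)}{|B_R^n|}=2\pi d,
\end{align}
where $d$ is the degree of $u$. Then $(u,A)$ is a vortex.
\end{theorem}

In $\R^6$ these are the hypotheses of the Gibbons conjecture, with the plane replaced by an arbitrary complex cone and unit density replaced by the degree. In $\R^5$ the distance may grow like $|x|^{1/2}$, as it does for the parabola $z_2^2=z_1$. No smoothness or multiplicity-one assumption is made.

The second result concerns cones that are not assumed to be complex. A \emph{regular cone} $\bC\subset\R^{n+2}$ is the cone over a closed, connected, oriented, embedded minimal submanifold $\Gamma^{n-1}\subset S^{n+1}$. The link carries a natural Dirac operator $\sD_\Gamma$, twisted by a square root of the normal bundle; see \eqref{Polar}. For a plane, its spectrum is $\pm(\frac{n-1}2+\mathbb N_0)$. We say that $\bC$ is \emph{isotropic} if at each point the norm $|\langle\II,\nu\rangle|$ of the second fundamental form is the same for all unit normals $\nu$. Complex cones are isotropic.

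\begin{theorem}[Spectral gap]\label{Gap}
Let $n\geq3$ and let $\bC\subset\R^{n+2}$ be a regular cone. Suppose that $(u_j,A_j)$ are stable critical points of $E_{\e_j}$ in $B_1$, with $\e_j\to0$, whose energy measures converge weakly to $2\pi\mathcal H^n|_{\bC}$. If $\sD_\Gamma$ has an eigenvalue in $(-\frac12,\frac12)$, then $\bC$ is isotropic. If $n=3$, there is no such eigenvalue.
\end{theorem}

This applies to regular multiplicity-one blow-downs of stable entire solutions. It also has a consequence in which the YMH equation does not appear.

\begin{corollary}\label{Minimising}
Let $\bC$ be a regular cone of codimension two which is area-minimising as an integral current. Then either $\bC$ is isotropic or $\sD_\Gamma$ has no eigenvalue in $(-\frac12,\frac12)$. In $\R^5$ the second alternative always holds.
\end{corollary}

The variations behind this corollary have infinite energy on $\bC$ itself. They become admissible only after the vertex has been smoothed by the YMH equation.

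On closed manifolds, the same method measures how unstable a non-holomorphic solution must be. The estimate is in the spirit of the index bounds of Taubes \cite{TaubesIndex} for Yang--Mills connections.

\begin{theorem}\label{Index}
Let $(u,A)$ be a critical point of $E_\e$ on a line bundle $\mathcal L$ over a flat torus $T^{2k}$, with $u\not\equiv0$. If $(u,A)$ is not a vortex, its Morse index is at least
\begin{align*}
\frac1{2^{k-1}k!}\left|\int_{T^{2k}}c_1(\mathcal L)^k\right|.
\end{align*}
\end{theorem}

These results fall short of a full classification of stable solutions in $\R^5$ or $\R^6$. Theorem \ref{Gibbons} assumes a rate of approach to the cone. Theorem \ref{Gap} reduces the Simons problem for regular minimising cones in $\R^5$ to links with a spectral gap, but does not exclude those links. We also do not know a stable, non-isotropic regular cone for which the gap fails.

All three theorems come from one identity. Consider pairs $\Psi=(\varphi,\lambda)$ of a charged and a neutral spinor, and the operator
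\begin{align*}
\DD\Psi=\bigl(\imath(D\varphi+\e^{-1}u\lambda),\,-\imath(D\lambda+\e^{-1}\bar u\varphi)\bigr),
\end{align*}
where $D$ is the Dirac operator. Each component $\varphi_\eta$ of $\varphi$ defines a variation of $u$. Let $H$ be the second variation, optimised in $A$ and averaged over multiplication by $\imath$. Theorem \ref{Identity} gives
\begin{align*}
\sum_\eta H(\varphi_\eta)+\frac12\iint G(x,y)\,|P(y)\varphi(x)+P(x)\varphi(y)|^2\leq\|\DD\Psi\|^2,
\end{align*}
where $P=\e^{-1}Du$ and $G$ is the Green function of $-\Delta+\e^{-2}|u|^2$. The double integral vanishes only if $\varphi=0$ or the solution is a vortex. Thus every zero mode of $\DD$ that can be cut off cheaply destabilises a non-holomorphic solution. The theorems use three sources of such modes: an explicit zero mode whose square is bounded by the K\"ahler excess, the failure of essential self-adjointness at the vertex of a cone, and the index theorem.

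In the plane, $\DD$ is the operator of Jackiw--Rossi \cite{JR} and Weinberg \cite{Weinberg}, and its modes along a vortex line were studied by Witten \cite{Witten}. The explicit zero modes \eqref{ZeroMode} are known in physics from broken supersymmetry \cite{DDT}. Testing stability with translations multiplied by $\imath$ goes back to Micallef, and for \eqref{Energy} to Cheng \cite{Cheng} and Badran \cite{Badran}. For the modes \eqref{ZeroMode}, our inequality is a nonlocal variant of Badran's. Stryker \cite{Stryker} has used harmonic spinors for stable surfaces in $\R^3$. What is new here is the identity for arbitrary $\Psi$.

Section \ref{Preliminary} fixes notation, and Section \ref{Identity_Section} proves the identity and Theorem \ref{Index}. The K\"ahler excess is estimated in Section \ref{Gibbons_Section}, which ends with Theorem \ref{Gibbons}. Section \ref{Limit_Section} computes the limits of $\DD$ and of the second variation near the nodal set, and Section \ref{Gap_Section} deduces Theorem \ref{Gap}. The appendix contains the approximation needed for Corollary \ref{Minimising}.

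\section{Preliminaries and notations}\label{Preliminary}

\subsection{Variational Equations}
Repeated indices are summed, and we write $\nabla=\nabla^A$ and $F=F_A$, so that $[\nabla_a,\nabla_b]=-\imath F_{ab}$. To remove $\e$ from the formulas, put
\begin{gather*}
v=\frac u\e,\qquad p=\nabla v,\qquad w=\frac{\e^{-2}-|v|^2}2,\\
L=-\Delta+|v|^2,\qquad e=|p|^2+|F|^2+w^2.
\end{gather*}
Then $E_\e=\e^2\int e$, and the Euler--Lagrange equations are
\begin{align}\label{EL}
\nabla^*\nabla v=wv,\qquad \partial_aF_{ab}=-\Im(\bar vp_b).
\end{align}
All solutions are smooth. Differentiation gives
\begin{align}\label{Bochner}
\partial_aw=-\Re(\bar vp_a),\qquad Lw=|p|^2,\qquad LF_{ab}=2\Im(\bar p_ap_b).
\end{align}

\subsection{Linearised operator}
For a variation $(\phi,B)$ of $(v,A)$, set
\begin{align}\label{Q}
\bQ(\phi,B)=\int|\nabla\phi|^2+(|v|^2-w)|\phi|^2+|\nabla B|^2+|v|^2|B|^2+4B_b\Im(\bar p_b\phi).
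\end{align}
The quadratic part of $\e^{-2}E_\e$ at $(v,A)$ equals $\bQ(\phi,B)-\int(d^*B+\Im(\bar v\phi))^2$; see \cite[Section 2.1]{Badran}. Hence stability in a domain $\Omega$ implies $\bQ\geq0$ on $H^1_0(\Omega)$, and the Morse index is at least the index of $\bQ$.

Let $\mathcal J$ be the operator associated with $\bQ$. It annihilates the translations $X_a=(p_a,F_{ab}\,dx^b)$. For real functions $f^a$ we therefore have
\begin{align}\label{Jacobi}
\mathcal J(f^aX_a)=-(\Delta f^a)X_a-2\,\partial_bf^a\,\nabla_bX_a.
\end{align}

\subsection{Two Dimensional Solutions}
A superscript $0$ refers to the radial degree-one vortex on $\R^2$ with $\e=1$ \cite{Taubes}. It satisfies $p^0_2=\imath p^0_1$ and $F^0_{12}=w^0$, with $p_1^0>0$ in the standard gauge. These quantities decay exponentially, and $L^0$ is invertible on $L^2$. The form $\bQ$ is nonnegative, and its kernel in $H^1(\R^2)$ is spanned by $X^0_1,X^0_2$ \cite{GS,Stuart}. These two fields are orthogonal, with squared norm $\pi$.

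\subsection{Spinors}
Let $2k$ be the even number among $n+2$ and $n+3$, and let $S$ be the spinor space of $\R^{2k}$. We use Hermitian matrices $\gamma_a$ with $\gamma_a\gamma_b+\gamma_b\gamma_a=2\delta_{ab}$. Hermitian products $(\cdot,\cdot)$ are linear in the first variable. Define
\begin{align*}
D=\gamma_a\nabla_a,\qquad P=p_a\gamma_a,\qquad \sF=\tfrac\imath2F_{ab}\gamma_a\gamma_b,\qquad M=w+\sF.
\end{align*}
On neutral spinors, $D$ is the flat operator. On charged spinors, $D^2=-\nabla^*\nabla-\sF$. Equations \eqref{EL} and \eqref{Bochner}, with $dF=0$, give
\begin{align}\label{Clifford}
DP=-vM,\qquad DM=-\bar vP,\qquad LM=P^*P,\qquad L(w-\sF)=PP^*.
\end{align}
The operator $\DD(\varphi,\lambda)=(\imath(D\varphi+v\lambda),-\imath(D\lambda+\bar v\varphi))$ is symmetric. For an $S$-valued function $\xi$, set $Z_\xi=(P\xi,M\xi)$. By \eqref{Clifford},
\begin{align}\label{ZeroMode}
\DD Z_\xi=(\imath\gamma_aP\,\partial_a\xi,\,-\imath\gamma_aM\,\partial_a\xi).
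\end{align}
In particular, $\DD Z_\xi=0$ if $\xi$ is constant.

Given an orthogonal complex structure $J$, choose coordinates with $Je_{2l-1}=e_{2l}$, and a unit spinor $\xi_J$ with $\gamma_{2l}\xi_J=\imath\gamma_{2l-1}\xi_J$ for all $l$. Then
\begin{align}\label{Pure}
|P\xi_J|^2=\sum_l|p_{2l-1}+\imath p_{2l}|^2,\qquad (M\xi_J,\xi_J)=w-\Lambda F,
\end{align}
and the component of $M\xi_J$ orthogonal to $\xi_J$ has norm a fixed multiple of $|F^{0,2}|$. Thus \eqref{Vortex} is equivalent to $Z_{\xi_J}=0$.

\section{Dirac operator and second variation}\label{Identity_Section}

In this section $G$ denotes both the inverse of $L$ on a domain $\Omega$ and its positive symmetric kernel. The domain is a ball with Dirichlet conditions, a flat torus with $u\not\equiv0$, or $\R^2$ with the planar vortex. In the last two cases $M=G(P^*P)$. On balls we use the following matrix form of the Modica inequalities of \cite{PS,NW,Badran}.

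\begin{lemma}\label{Modica}
\begin{enumerate}[i)]
\item If $\e=1$ and $(u,A)$ is an entire solution with $E_1(u,A;B_R)\leq CR^n$ for $R\geq1$, then $0\leq M\leq2w$ and $|F|\leq w$. Moreover, $M\geq G(P^*P)$ on every ball.
\item If $(u,A)$ is a solution in $B_4$ with $E_\e(u,A;B_4)\leq E_0$, and $\Omega=B_3$, then $M-G(P^*P)\geq-C(E_0)\e$ in $B_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be the negative part of the least eigenvalue of $M$. Since $L(M\xi,\xi)=|P\xi|^2\geq0$ for constant $\xi$, we have $Lh\leq0$ weakly. So $h$ is subharmonic, and $h^2\leq Ce$.

In case i), the mean-value inequality gives $h(x)^2\leq CR^{-2}$ for all large $R$, so $M\geq0$. The same argument applies to $w-\sF$. Hence $-w\leq\sF\leq w$, and taking the trace of $\sF^2$ gives $|F|\leq w$. The last assertion follows from the maximum principle.

In case ii), the mean-value inequality gives $h\leq C/\e$ on $\overline{B_3}$. Let $h_0$ solve $Lh_0=0$ in $B_3$ with boundary values $h$. Then $0\leq h_0\leq C/\e$ and $M-G(P^*P)\geq-h_0$. For a cutoff $\chi$ we have $\int\chi^2|v|^2h_0^2\leq\int|\nabla\chi|^2h_0^2$. Also, $|v|^2\geq1/(2\e^2)$ outside a set of volume $CE_0\e^2$. Therefore
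\begin{align*}
\int\chi^2h_0^2\leq C\e^2\sup_{\spt\chi}h_0^2.
\end{align*}
As $h_0$ is subharmonic, its supremum improves by a factor $C\e$ on passing to a smaller ball. Two such steps give $h_0\leq C\e$ in $B_2$.
\end{proof}

For a section $\phi$, put $\beta=G(\bar p\phi)$, which is a complex one-form, and define the variation
\begin{align*}
V(\phi)=(\phi,-2\Im\beta).
\end{align*}
The Hermitian form $H$ is given by
\begin{align}\label{H}
\begin{aligned}
H(\phi)&=\tfrac12\bigl(\bQ(V(\phi))+\bQ(V(\imath\phi))\bigr)\\
&=\int|\nabla\phi|^2+(|v|^2-w)|\phi|^2-2\bigl(G(\bar p_b\phi),\bar p_b\phi\bigr),
\end{aligned}
\end{align}
where the second line follows from \eqref{Q}. For $\eta$ in an orthonormal basis of $S$, write $\varphi_\eta=(\varphi,\eta)$. Finally, set
\begin{align*}
\mathcal E(\varphi)=\frac12\iint_{\Omega\times\Omega}G(x,y)\,|P(y)\varphi(x)+P(x)\varphi(y)|^2\,dx\,dy.
\end{align*}

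\begin{theorem}\label{Identity}
For $\Psi=(\varphi,\lambda)\in H^1_0(\Omega)$ and $\theta=\lambda-G(P^*\varphi)$,
\begin{align}\label{MainIdentity}
\|\DD\Psi\|^2=\sum_\eta H(\varphi_\eta)+\mathcal E(\varphi)+\int\bigl((M-G(P^*P))\varphi,\varphi\bigr)+\int(L\theta,\theta).
\end{align}
\end{theorem}

\begin{proof}
Since $D$ is skew-adjoint and $D(v\lambda)=P\lambda+vD\lambda$, the mixed terms in $\|\DD\Psi\|^2$ add up to $-2\Re\int(P^*\varphi,\lambda)$. Using the formula for $D^2$ and completing the square in $\lambda$, we get
\begin{align*}
\|\DD\Psi\|^2=\int|\nabla\varphi|^2+\bigl((|v|^2+\sF)\varphi,\varphi\bigr)-\bigl(G(P^*\varphi),P^*\varphi\bigr)+(L\theta,\theta).
\end{align*}
Subtracting the sum of \eqref{H} over $\eta$ leaves
\begin{align*}
\int(M\varphi,\varphi)+\int(L\theta,\theta)+\iint G(x,y)\Bigl(\bigl[2p_b(x)\bar p_b(y)-P(x)P^*(y)\bigr]\varphi(y),\varphi(x)\Bigr).
\end{align*}
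By the Clifford relation, the square bracket equals $P^*(y)P(x)$. The double integral is therefore
\begin{align*}
\iint G(x,y)\bigl(P(x)\varphi(y),P(y)\varphi(x)\bigr).
\end{align*}
On the other hand, $\int(G(P^*P)\varphi,\varphi)=\iint G(x,y)|P(y)\varphi(x)|^2$. By the symmetry of $G$, these two expressions add up to $\mathcal E(\varphi)$.
\end{proof}

\begin{lemma}\label{Rigidity}
Let $u\not\equiv0$, and let $\Psi=(\varphi,\lambda)\not\equiv0$ solve $\DD\Psi=0$ on $\R^{n+2}$ or on a flat torus. Then $\varphi\not\equiv0$. If $P(y)\varphi(x)+P(x)\varphi(y)=0$ for all $x,y$, then $(u,A)$ is a vortex.
\end{lemma}

\begin{proof}
By unique continuation, $v\neq0$ on a dense set. So $\varphi\equiv0$ would imply $\lambda\equiv0$.

Write $\Theta(x,y)=P(y)\varphi(x)+P(x)\varphi(y)$ and $q(x,y)=p_a(x)p_a(y)$. The Clifford relation gives
\begin{multline*}
P(x)\Theta(y,z)+P(y)\Theta(x,z)+P(z)\Theta(x,y)\\
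=2\bigl[q(x,y)\varphi(z)+q(x,z)\varphi(y)+q(y,z)\varphi(x)\bigr].
\end{multline*}
Suppose $\Theta\equiv0$, and fix $z$ with $\varphi(z)\neq0$. Taking $x=y=z$ gives $q(z,z)=0$. Taking $y=z$ then gives $q(\cdot,z)=0$, and the general case gives $q\equiv0$. The vectors $p(x)$ thus lie in a maximal isotropic subspace of $\C^{2k}$. This subspace consists of the $(1,0)$-forms of an orthogonal complex structure $J$, so $P\xi_J=0$. By \eqref{Clifford}, $vM\xi_J=0$. Hence $Z_{\xi_J}=0$.
\end{proof}

\begin{corollary}\label{Criterion}
Let $(u,A)$ be a stable entire solution as in Lemma \ref{Modica} i), and let $\Psi\not\equiv0$ solve $\DD\Psi=0$. Suppose that there are compactly supported Lipschitz functions $\chi_l\to1$, locally uniformly, with $\int|\nabla\chi_l|^2|\Psi|^2\to0$. Then $(u,A)$ is a vortex.
\end{corollary}

\begin{proof}
The energy bound excludes $u\equiv0$. Apply \eqref{MainIdentity} to $\chi_l\Psi$ on a ball containing its support. Every term on the right is nonnegative, and $|\DD(\chi_l\Psi)|=|\nabla\chi_l||\Psi|$. So $\mathcal E(\chi_l\varphi)\to0$. Green functions increase with the ball, and Fatou's lemma gives $\Theta\equiv0$. Now apply Lemma \ref{Rigidity}.
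\end{proof}

\begin{proof}[Proof of Theorem \ref{Index}]
The operator $\DD$ interchanges $(S^+\otimes\mathcal L)\oplus S^-$ and $(S^-\otimes\mathcal L)\oplus S^+$. By the Atiyah--Singer theorem, its index between these bundles is $\pm N$, where $N=|\int c_1(\mathcal L)^k|/k!$. On one of them, the kernel therefore has complex dimension at least $N$.

For $\Psi\neq0$ in this kernel, \eqref{MainIdentity} and Lemma \ref{Rigidity} give $\sum_\eta H(\varphi_\eta)\leq-\mathcal E(\varphi)<0$. The map $\Psi\mapsto\varphi$ is injective, and $\varphi$ has $2^{k-1}$ components. Hence $H$ is negative definite on a complex space $W$ of dimension $m\geq2^{1-k}N$.

Suppose that $\bQ\circ V$ had index less than $m$ on $W$. It would then be nonnegative on a real subspace $W_0$ of dimension greater than $m$. A nonzero $\phi\in W_0\cap\imath W_0$ would satisfy $H(\phi)\geq0$ by \eqref{H}, a contradiction.
\end{proof}

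\section{K\"ahler excess and Gibbons property}\label{Gibbons_Section}

Throughout this section $\e=1$, so $v=u$. On $\C^3$ with its standard complex structure $J$, define the \emph{K\"ahler excess}
\begin{align*}
\kappa=|P\xi_J|^2+2w(w-\Lambda F).
\end{align*}
For solutions as in Lemma \ref{Modica} i) we have $M^2\leq2wM$, and hence
\begin{align}\label{Kappa}
|Z_{\xi_J}|^2\leq\kappa\leq Ce.
\end{align}
The next estimate does not use stability.

\begin{proposition}\label{Excess}
Let $(u,A)$ be an entire solution on $\C^3$ and $X$ a complex cone. Suppose that $\dist(x,X)\leq K(1+|x|)^\alpha$ on $\{|u|\leq1-b\}$, where $0\leq\alpha<1$. Suppose also that the winding number of $u$ on complex lines is $d\geq0$, and that \eqref{Density} holds with $n=4$. Then
\begin{align*}
\int_{B_R}|x|^{-2}\kappa\leq C\int_1^Rs^{2\alpha-1}\,ds\qquad\text{for }R\geq2.
\end{align*}
\end{proposition}

\begin{proof}
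Let $\hat x=x/|x|$, $\rho=|\nabla_{\hat x}u|^2+|\iota_{\hat x}F|^2$ and $\Theta_\infty=2\pi d|B_1^4|$. Put $j=\Im(\bar u\nabla u)$, and consider the Jacobian
\begin{align*}
\mathbf J=d(A+j),\qquad \mathbf J_{ab}=2\Im(\bar p_ap_b)+2wF_{ab},
\end{align*}
together with its normalised flux $\Phi(s)=s^{-4}\int_{B_s}\Lambda\mathbf J$.

\medskip
\noindent\textbf{Claim 1.} For every $R>0$,
\begin{align}\label{Claim1}
\int_0^R\left(s^{-3}\int_{B_s}\kappa+s^{-2}\int_{\partial B_s}\rho\right)ds\leq\int_0^Rs\,(\Theta_\infty-\Phi(s))\,ds.
\end{align}

\begin{proof}[Proof of Claim 1]
The tensor $e\delta_{ab}-2\Re(\bar p_ap_b)-2F_{ac}F_{bc}$ is divergence-free, and its trace in $\R^6$ is $2e+2|p|^2+4w^2$. Testing with the position vector gives, for $E(s)=\int_{B_s}e$,
\begin{align}\label{Monotonicity}
\bigl(s^{-2}E(s)\bigr)'=2s^{-2}\int_{\partial B_s}\rho+2s^{-3}\int_{B_s}(|p|^2+2w^2).
\end{align}
Since $|F|\leq w$, we have $|p|^2+2w^2\geq e$. Thus $s^{-4}E(s)$ is nondecreasing, and $E(R)\leq\Theta_\infty R^4$. By \eqref{Pure},
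\begin{align*}
|p|^2+2w^2=\kappa+\Lambda\mathbf J.
\end{align*}
Integrating \eqref{Monotonicity} over $(0,R)$ proves the claim.
\end{proof}

\noindent\textbf{Claim 2.} For all large $s$,
\begin{align}\label{Claim2}
|\Theta_\infty-\Phi(s)|\leq Cs^{\alpha-4}\int_{\partial B_s}e^{1/2}(\kappa+\rho)^{1/2}.
\end{align}

\begin{proof}[Proof of Claim 2]
We use the standard modification of the Jacobian supported in the vortex core; compare \cite{BGH}. Let $\vartheta$ be smooth on $[0,1]$, with $\vartheta(t)=1/t$ for $t\geq(1-b)^2$, and put $\omega=A+\vartheta(|u|^2)j$. Where $|u|\geq1-b$, the form $\omega$ is the differential of the phase of $u$. Both $\vartheta(|u|^2)-1$ and $1-|u|^2\vartheta(|u|^2)$ are $O(w)$. Hence, for a unit vector $\tau$,
\begin{align*}
|(\omega-A-j)(\tau)|+|\iota_\tau d\omega|\leq Ce^{1/2}\bigl(|\nabla_\tau u|+|\iota_\tau F|\bigr).
\end{align*}
Take $\tau=J\hat x$. By \eqref{Pure} and \eqref{Kappa}, $|\bar\partial_Au|^2+|F^{0,2}|^2\leq C\kappa$. So the derivatives in the direction $J\hat x$ are controlled by the radial ones, and
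\begin{align}\label{Hopf}
|(\omega-A-j)(J\hat x)|+|\iota_{J\hat x}d\omega|\leq Ce^{1/2}(\kappa+\rho)^{1/2}.
\end{align}

Give $\C P^2$ the quotient metric of the unit sphere, so that its volume is $|B^4_1|$. For a complex line $\ell$, put $g(\ell)=\int_{\ell\cap\partial B_s}\omega$. The divergence theorem and integration along the Hopf fibres give
\begin{align}\label{Fibres}
\Phi(s)=s^{-4}\int_{\partial B_s}(A+j)(J\hat x),\qquad \int_{\C P^2}g=s^{-4}\int_{\partial B_s}\omega(J\hat x).
\end{align}
Moving $\ell$ with unit speed moves the circle $\ell\cap\partial B_s$ with speed $s$. Therefore
\begin{align}\label{Gradient}
\int_{\C P^2}|\nabla g|\leq Cs^{-3}\int_{\partial B_s}|\iota_{J\hat x}d\omega|.
\end{align}

Let $Y\subset\C P^2$ be the curve defined by $X$, and let $\delta=C_1s^{\alpha-1}$ with $C_1$ large. If $\dist(\ell,Y)\geq\delta$, then $|u|>1-b$ on $\ell\setminus B_s$, so $g(\ell)=2\pi d$. The area of $Y$ in a small ball of radius $r$ centred on $Y$ is comparable to $r^2$, by Lelong's monotonicity formula \cite[Chapter III]{Demailly}. Consequently, the $\delta$-neighbourhood of $Y$ occupies a fraction at most $CN^{-2}$ of any ball of radius $N\delta$. Fix $N$ so that this fraction is less than $\frac12$. The Poincar\'e inequality, on a cover by such balls with bounded overlap, gives
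\begin{align*}
\int_{\C P^2}|g-2\pi d|\leq C\delta\int_{\C P^2}|\nabla g|.
\end{align*}
Combining this with \eqref{Hopf}, \eqref{Fibres} and \eqref{Gradient} proves the claim.
\end{proof}

Set $\mathcal K(R)=\int_{B_R}|x|^{-2}(\kappa+\rho)$ and $\mathcal I(R)=\int_1^Rs^{2\alpha-1}ds$. The left-hand side of \eqref{Claim1} is at least $c\mathcal K(R/2)$. By \eqref{Claim2}, the Cauchy--Schwarz inequality and $E(s)\leq Cs^4$,
\begin{align*}
\mathcal K(R/2)\leq C+C\left(\int_{B_R\setminus B_1}|x|^{2\alpha-4}e\right)^{1/2}\mathcal K(R)^{1/2}\leq C\mathcal I(R)+\tfrac1{32}\mathcal K(R)
\end{align*}
for $R\geq2$. We have $\mathcal K(R)\leq CR^2$ and $\mathcal I(2^lR)\leq C4^l\mathcal I(R)$. Iterating over the radii $2^lR$ therefore gives $\mathcal K(R)\leq C\mathcal I(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Gibbons}]
Replacing $(u,A)$ by $(\bar u,-A)$ if necessary, we may assume that the winding number is $d\geq0$. For $R>2$, let $\chi_R$ equal $1$ on $B_1$, $1-\log|x|/\log R$ on $B_R\setminus B_1$, and $0$ elsewhere.

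If $n=4$, Proposition \ref{Excess} with $\alpha=0$ gives
\begin{align}\label{LogBound}
\int_{B_R\setminus B_1}|x|^{-2}\kappa\leq C\log R.
\end{align}
If $n=3$, extend the solution trivially to $\C^3$. The degree and the density in \eqref{Density} are unchanged, and Proposition \ref{Excess} applies with $\alpha=\frac12$. It gives $\int_{B^6_R}\kappa\leq CR^3$. Since $\kappa$ is independent of the added variable, $\int_{B^5_R}\kappa\leq CR^2$, and \eqref{LogBound} holds in $\R^5$.

In both cases, \eqref{Kappa} gives $\int|\nabla\chi_R|^2|Z_{\xi_J}|^2\leq C/\log R$. If $Z_{\xi_J}\equiv0$, the solution is a vortex. Otherwise Corollary \ref{Criterion} applies to $\Psi=Z_{\xi_J}$.
\end{proof}

\section{Limits near the nodal set}\label{Limit_Section}

We now work under the hypotheses of Theorem \ref{Gap} and write $\e=\e_j$. By dilating about the vertex and taking a diagonal sequence, we may assume that the solutions are defined on balls $B_{R_j}$ with $R_j\to\infty$, and that the energy measures converge to $2\pi\mathcal H^n|_{\bC}$ on all of $\R^{n+2}$. Put $\bC^*=\bC\setminus\{0\}$.

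Let $\nu_1,\nu_2$ be a local oriented normal frame. We write $I$ for the rotation with $I\nu_1=\nu_2$. The Simons operator and the Jacobi operator on normal fields are
\begin{align*}
\mathcal At=\langle\II_{il},t\rangle\II_{il},\qquad \mathcal J_{\bC}=-\Delta^\perp-\mathcal A.
\end{align*}
The cone is isotropic exactly when the trace-free part $\mathcal A^\circ$ vanishes.

\subsection{Dirac operator of the cone}
Let $\Pi=\frac12(1+\imath\gamma(\nu_1)\gamma(\nu_2))$, and let $\mathcal S\subset\bC^*\times S$ be its image. For an orthonormal tangent frame $e_l$, define
\begin{align*}
\sD\sigma=-\imath\,\Pi\gamma(e_l)\partial_{e_l}\sigma,\qquad\sigma\in C^\infty(\bC^*,\mathcal S).
\end{align*}
This is the Dirac operator of $\bC^*$ twisted by a square root of the normal bundle. In polar coordinates,
\begin{align}\label{Polar}
\sD=-\imath\gamma(\hat x)\left(\partial_r+\frac{n-1}{2r}-\frac{\sD_\Gamma}r\right).
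\end{align}
This formula defines $\sD_\Gamma$. It is self-adjoint and elliptic on $\Gamma$, and it anticommutes with $\gamma(\hat x)$.

\subsection{Structure of the solutions}
Let $M_j$ be the nodal set of $u_j$. Near $M_j$ we use Fermi coordinates, with normal variable $\e z$. For a constant unit vector $\mathbf e$, let $\mathbf e^\top(x)$ be its projection onto the tangent space of $M_j$ at the point nearest to $x$. For a vector field $W$, put $Y_W=\e^2W^aX_a$.

\begin{proposition}[Nguyen--Wang]\label{NW}
Let $K\subset\bC^*$ be compact. In a fixed neighbourhood of $K$, the following statements hold for large $j$.
\begin{enumerate}[i)]
\item The sets $M_j$ are normal graphs over $\bC$ and converge to $\bC$ in $C^{2,\alpha}$ for every $\alpha<1$.
\item The rescalings by $\e^{-1}$ about nodal points converge smoothly, modulo gauge, to the planar vortex.
\item There are $c,C>0$ such that
\begin{align*}
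|Y_{\mathbf e}|+\e|\nabla Y_{\mathbf e}|+\e^2|w|&\leq Ce^{-c|z|},\\
|Y_{\mathbf e^\top}|+\e|\nabla Y_{\mathbf e^\top}|&\leq C\e^{3/2}e^{-c|z|}.
\end{align*}
\end{enumerate}
\end{proposition}

\begin{proof}
Small balls centred on $\bC^*$ have almost unit density, and by the clearing-out estimates of \cite{PS} they meet the vortex core. The statements are gauge-invariant, so we may impose the Coulomb--Neumann gauge on each ball. Parts i) and ii) are then \cite[Theorems 1.4 and A.2]{NW}.

For iii), we use the tubular approximation of \cite[Lemma 9.2]{NW}, in rescaled coordinates. Its covariant derivative has no tangential component. The tangential components of its curvature are multiples of the normal curvature of $M_j$, and have size $O(\e^{2-\delta}e^{-c|z|})$ for every $\delta>0$. On bounded sets in $z$, the solution differs from the approximation by $O(\e^{2-\delta})$ in $C^2$, modulo gauge. For large $|z|$, the moduli and the curvatures differ by $O(\e^{2-\delta}e^{-c|z|})$ in $C^1$, by \cite[Claim 3 in the proof of Lemma 9.3]{NW}. Interpolation with the interior bounds for higher derivatives gives the same estimate in $C^2$, after increasing $\delta$ slightly and decreasing $c$. In this region, and in rescaled coordinates,
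\begin{align*}
\nabla u=\frac u{|u|}\left(d|u|+\frac{\imath\,d^*F}{|u|}\right).
\end{align*}
Both bounds follow.
\end{proof}

After conjugating the solutions if necessary, we assume that their transverse degree is $+1$. We project $\nu_1,\nu_2$ to an orthonormal normal frame of $M_j$. On bounded sets in $z$ we use the gauge in which $\nabla_{\nu_1}u_j>0$. In this gauge the rescaled pair converges to the planar vortex in its standard gauge.

For fields $\Theta_j$ that are bounded in $L^2$ near $\bC^*$, let $\widehat\Theta_j(y,z)$ be $\e\Theta_j$ in these coordinates, with $y\in\bC^*$. A subsequence converges weakly in $L^2_{\mathrm{loc}}(\bC^*\times\R^2)$, and we call the limit $\widehat\Theta$ the \emph{profile} of $\Theta_j$. Suppose that $\Theta_j'$ is supported near a compact subset of $\bC^*$, and that $\widehat\Theta_j'$ converges locally uniformly and is bounded by $Ce^{-c|z|}$. Then $\int(\Theta_j,\Theta_j')$ converges to the product of the profiles in $L^2(\bC\times\R^2)$.

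\subsection{Limit of the Dirac operator}
We extend sections $f\in C_c^\infty(\bC^*,\mathcal S)$ to be constant along normals near $\bC^*$, and then cut them off. The profile of $\e Z_f$ is $Z^0_{f(y)}$, where
\begin{align}\label{Planar}
P^0=2p_1^0\,\gamma(\nu_1)\Pi,\qquad M^0=2w^0\Pi,\qquad\int_{\R^2}|Z^0_\xi|^2=4\pi|\Pi\xi|^2.
\end{align}

\begin{lemma}\label{DiracLimit}
Suppose that $\Psi_j$ is bounded in $L^2$ and $(\DD\mp\imath)\Psi_j=\e Z_f$. Then its profile is $Z^0_{\sigma(y)}$, where $\sigma\in L^2(\bC,\mathcal S)$ solves $(\sD\mp\imath)\sigma=f$ on $\bC^*$.
\end{lemma}

\begin{proof}
Since $\e\DD\Psi_j\to0$ in $L^2$, testing with compactly supported functions of $(y,z)$ shows that $\widehat\Psi(y,\cdot)=(\varphi,\lambda)$ lies in the $L^2$ kernel of the planar operator $\DD^0$, for almost every $y$.

We identify this kernel using \eqref{MainIdentity} on $\R^2$, where every term on the right is nonnegative and must vanish. From $H(\varphi_\eta)=0$ and the nondegeneracy of the vortex, $\varphi=p^0_1\zeta$ for a constant spinor $\zeta$. From $\mathcal E(\varphi)=0$ we get $\Pi\zeta=0$, so $\varphi=P^0\xi$ with $\xi\in\mathcal S$. From $\theta=0$ we get $\lambda=M^0\xi$. Thus $\widehat\Psi=Z^0_\sigma$, and $\sigma\in L^2$ by \eqref{Planar}.

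Let $g\in C_c^\infty(\bC^*,\mathcal S)$. The tangential matrices $\gamma(e_l)$ anticommute with $P^0$ and commute with $M^0$. By \eqref{ZeroMode}, the profile of $\e\DD Z_g$ is therefore $Z^0_{\sD g}$. Passing to the limit in
\begin{align*}
\int(\e Z_f,\e Z_g)=\int(\Psi_j,(\DD\pm\imath)\e Z_g)
\end{align*}
gives $\int_{\bC}(f,g)=\int_{\bC}(\sigma,(\sD\pm\imath)g)$.
\end{proof}

\subsection{Limit of the Jacobi operator}

\begin{lemma}\label{JacobiLimit}
Let $t$ be a smooth normal field with compact support in $\bC^*\cap B_1$. There are variations $T_j$, supported in a small neighbourhood of $\spt t$, with the following property. If $V_j$ is bounded in $L^2$ on that neighbourhood and has profile $s^\alpha(y)X^0_\alpha$, where $s=s^\alpha\nu_\alpha$, then
\begin{align*}
\bQ(V_j,T_j)\to\pi\int_{\bC}\langle s,\mathcal J_{\bC}t\rangle.
\end{align*}
Moreover, $\bQ(T_j)\to\pi\int_{\bC}\langle t,\mathcal J_{\bC}t\rangle$.
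\end{lemma}

\begin{proof}
Mollify the graph function of $M_j$ at scale $\e^{2/3}$. By the $C^{2,3/4}$ bound, the resulting submanifold $\widetilde M_j$ is within $C\e^{7/6}$ of $M_j$ in $C^1$, converges to $\bC$ in $C^2$, and has third derivatives bounded by $C\e^{-1/6}$. Let $f=(f^a)$ be the composition of a fixed smooth extension of $t$ with the nearest-point projection onto $\widetilde M_j$. We cut $f$ off at a fixed distance from $\bC$, which produces only exponentially small errors. The derivatives of $f$ normal to $M_j$ are $O(\e^{7/6})$. On bounded sets in $z$, its tangential derivatives converge to those of $t$, and $\Delta f\to\Delta_{\bC}t$ componentwise. Set
\begin{align*}
T_j=\e f^aX_a=\e^{-1}f^aY_a.
\end{align*}
Its profile is $t^\alpha X^0_\alpha$.

We compute \eqref{Jacobi} at a point $x$, using the frame $e_i,\nu_\alpha$ at the nearest point of $M_j$ as a constant frame. Below, $o(1)$ denotes terms that tend to zero locally uniformly in $z$ and are bounded by $Ce^{-c|z|}$. Split the constant vector $e_i$ into its tangential and normal parts at nearby points. Proposition \ref{NW} iii) and the Weingarten formula then give, at $x$,
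\begin{align*}
\e^{-1}Y_i=o(1),\qquad \nabla_lY_i=-\II^\alpha_{il}Y_\alpha+o(1),\qquad\nabla_\beta Y_i=o(1).
\end{align*}
The identities $\nabla_ip_a=\nabla_ap_i-\imath F_{ia}v$ and $\partial_iF_{ac}=\partial_aF_{ic}-\partial_cF_{ia}$ now show that
\begin{align*}
\nabla_iY_a=\nabla_aY_i+(0,\Theta_{ia})+o(1),
\end{align*}
where $\Theta_{ia}$ is a bounded one-form with only tangential components. The normal derivatives of $f$ contribute $O(\e^{7/6})|\nabla Y|=o(1)$. Since $\langle\partial_it,e_l\rangle=-\langle\II_{il},t\rangle$, we obtain
\begin{align*}
\partial_bf^a\,\nabla_bY_a=(\mathcal At)^\alpha Y_\alpha+(0,\Theta)+o(1),
\end{align*}
with $\Theta$ tangential. Also $(\Delta f^a)Y_a=(\Delta^\perp t-\mathcal At)^\alpha Y_\alpha+o(1)$.

By \eqref{Jacobi}, the profile of $\mathcal JT_j$ is $(\mathcal J_{\bC}t)^\alpha X^0_\alpha$ plus a tangential one-form. The latter is pointwise orthogonal to $X^0_1$ and $X^0_2$. Both limits follow from $\bQ(V_j,T_j)=\int\langle V_j,\mathcal JT_j\rangle$.
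\end{proof}

\section{Spectral gap for limit cones}\label{Gap_Section}

We first record the behaviour at the vertex of spinors in the maximal domain of $\sD$. This is classical; see \cite{Chou}.

\begin{lemma}\label{Expansion}
Let $\sigma$ be smooth on $\bC^*$, with $\sigma,\sD\sigma\in L^2$. There are spinors $\phi_\mu$ with $\sD_\Gamma\phi_\mu=\mu\phi_\mu$ such that, as $r\to0$,
\begin{align}\label{Asymptotics}
r^{\frac{n-1}2}\sigma(r\,\cdot)=\sum_{|\mu|<1/2}r^\mu\phi_\mu+O\bigl(r^{1/2}|\log r|^{1/2}\bigr)\qquad\text{in }L^2(\Gamma).
\end{align}
\end{lemma}

\begin{proof}
Expand the left-hand side in an orthonormal eigenbasis, with coefficients $g_l(r)$ and eigenvalues $\mu_l$. By \eqref{Polar}, $g_l'-\mu_lg_l/r=h_l$, where $\sum_l\|h_l\|_{L^2}^2<\infty$. If $\mu_l<\frac12$, then
\begin{align*}
g_l=a_lr^{\mu_l}+r^{\mu_l}\int_0^rs^{-\mu_l}h_l\,ds,
\end{align*}
and the last term is at most $Cr^{1/2}\|h_l\|$. Square-integrability forces $a_l=0$ when $\mu_l\leq-\frac12$. If $\mu_l\geq\frac12$, integration from $r=1$ gives $|g_l|\leq r^{1/2}(|g_l(1)|+|\log r|^{1/2}\|h_l\|)$. It remains to sum the squares.
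\end{proof}

\begin{proof}[Proof of Theorem \ref{Gap}]
Suppose that $\sD_\Gamma$ has an eigenvalue in $(-\frac12,\frac12)$. Cut off $v_j$ and $A_j$ outside $B_{R_j-1}$ and extend them by zero. The resulting operator $\DD$ is a bounded perturbation of a constant-coefficient operator, and is self-adjoint on $L^2(\R^{n+2})$. For $f\in C_c^\infty(\bC^*,\mathcal S)$, set
\begin{align*}
\Psi_j=(\varphi_j,\lambda_j)=(\DD\mp\imath)^{-1}\e Z_f.
\end{align*}
Then $\|\Psi_j\|+\|\DD\Psi_j\|\leq C$. Let $\sigma$ be the limit given by Lemma \ref{DiracLimit}. It is smooth on $\bC^*$ by ellipticity.

\medskip
\noindent\textbf{Claim 1.} For a suitable choice of $f$ and of the sign, some $\phi_\mu$ in the expansion \eqref{Asymptotics} of $\sigma$ is nonzero.

\begin{proof}[Proof of Claim 1]
Let $\sD_\Gamma\phi=\mu\phi$ with $|\mu|<\frac12$ and $\phi\neq0$. Let $\chi$ be a radial cutoff equal to one near the vertex. The spinors
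\begin{align*}
\sigma_1=\chi r^{\mu-\frac{n-1}2}\phi,\qquad\sigma_2=\chi r^{-\mu-\frac{n-1}2}\gamma(\hat x)\phi
\end{align*}
and their images under $\sD$ lie in $L^2$. By \eqref{Polar},
\begin{align*}
\int_{\bC}(\sD\sigma_1,\sigma_2)-(\sigma_1,\sD\sigma_2)=\imath\|\phi\|_{L^2(\Gamma)}^2\neq0.
\end{align*}
Hence $\sD$ is not essentially self-adjoint on $C_c^\infty(\bC^*,\mathcal S)$. For one choice of sign there is a nonzero $\psi\in L^2$ with $(\sD\pm\imath)\psi=0$. Choose $f$ with $\int(f,\psi)\neq0$. Since $\sigma$ and $\psi$ are square-integrable at infinity, Green's formula gives
\begin{align*}
\int_{\bC}(f,\psi)=\lim_{r\to0}\,\imath\int_{\bC\cap\partial B_r}(\gamma(\hat x)\sigma,\psi).
\end{align*}
By Lemma \ref{Expansion}, $r^{(n-1)/2}\psi(r\,\cdot)=O(r^{\mu_0})$ for some $\mu_0>-\frac12$. If all the coefficients $\phi_\mu$ of $\sigma$ vanished, the limit would be zero.
\end{proof}

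For $\eta$ in an orthonormal basis of $S$, define a normal field $s_\eta(\sigma)=s^\alpha\nu_\alpha$ by
\begin{align*}
s^1+\imath s^2=2(\gamma(\nu_1)\sigma,\eta).
\end{align*}
It does not depend on the oriented frame, and $\sum_\eta|s_\eta(\sigma)|^2=4|\sigma|^2$.

\medskip
\noindent\textbf{Claim 2.} For every $\eta$ and every normal field $t$ with compact support in $\bC^*\cap B_1$,
\begin{align}\label{Dual}
\left|\int_{\bC}\langle\mathcal A^\circ s_\eta(\sigma),t\rangle\right|\leq C\|\nabla^\perp t\|_{L^2(\bC)}.
\end{align}

\begin{proof}[Proof of Claim 2]
Let $\chi\in C_c^\infty(B_2)$ equal one on $B_1$. Apply \eqref{MainIdentity} to $\chi\Psi_j$ on $\Omega=B_3$. By Lemma \ref{Modica} ii), $\sum_\eta H(\chi\varphi_{j,\eta})\leq C$. Fix $\eta$ and write $\phi_j=\chi\varphi_{j,\eta}$. Stability and \eqref{H} give
\begin{align}\label{Bounded}
0\leq\bQ(V(\phi_j))\leq C,\qquad0\leq\bQ(V(\imath\phi_j))\leq C.
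\end{align}

We next find the profiles of these two variations. Let $\beta_j=G(\bar p\phi_j)$. The trace of the inequality in Lemma \ref{Modica} ii) gives $G(|p|^2)\leq C\e^{-2}$ on $B_2$. By the symmetry and positivity of $G$,
\begin{align*}
\int|\nabla\beta_j|^2+|v|^2|\beta_j|^2=\int\bigl(G(\bar p\phi_j),\bar p\phi_j\bigr)\leq\int G(|p|^2)|\phi_j|^2\leq C\e^{-2}.
\end{align*}
Near compact subsets of $\bC^*\cap B_1$, Proposition \ref{NW} and the Poincar\'e inequality at scale $\e$ show that $\beta_j$ and $\e\nabla\beta_j$ are bounded in $L^2$. The profile of $\beta_j$ solves $L^0\widehat\beta=\bar p^0\widehat\phi$ on almost every normal plane.

By \eqref{Planar}, $\widehat\phi=s^\alpha p^0_\alpha$ over $\bC^*\cap B_1$, where $s=s_\eta(\sigma)$. The last equation in \eqref{Bochner} then gives $-2\Im\widehat\beta_b=s^\alpha F^0_{\alpha b}$. Thus the profile of $V(\phi_j)$ is $s^\alpha X^0_\alpha$. In the same way, the profile of $V(\imath\phi_j)$ is $(Is)^\alpha X^0_\alpha$.

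Now apply the Cauchy--Schwarz inequality for the nonnegative form $\bQ$. Using \eqref{Bounded}, Lemma \ref{JacobiLimit} for $t$ and $It$, and $\mathcal A\geq0$, we obtain
\begin{align*}
\left|\int_{\bC}\langle s,\mathcal J_{\bC}t\rangle\right|+\left|\int_{\bC}\langle Is,\mathcal J_{\bC}It\rangle\right|\leq C\|\nabla^\perp t\|_{L^2}.
\end{align*}
The rotation $I$ commutes with $\Delta^\perp$ and anticommutes with $\mathcal A^\circ$. So the difference of the two integrals is $-2\int\langle\mathcal A^\circ s,t\rangle$.
\end{proof}

Let $\mu$ be the least eigenvalue with $\phi_\mu\neq0$ in the expansion of $\sigma$, and put $\sigma_\mu=|x|^{\mu-(n-1)/2}\phi_\mu$. Fix a compactly supported normal field $t$ on $\bC^*$, and apply \eqref{Dual} to $t(\cdot/r)$ as $r\to0$. The tensor $\mathcal A^\circ$ is homogeneous of degree $-2$, so \eqref{Asymptotics} gives
\begin{align*}
r^{\mu-\frac12}\left|\int_{\bC}\langle\mathcal A^\circ s_\eta(\sigma_\mu),t\rangle+o(1)\right|\leq C\|\nabla^\perp t\|_{L^2}.
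\end{align*}
Since $\mu<\frac12$, it follows that $\mathcal A^\circ s_\eta(\sigma_\mu)=0$ for every $\eta$. A nonzero trace-free symmetric $2\times2$ matrix is invertible. Hence $\mathcal A^\circ=0$ wherever $\phi_\mu\neq0$. This set is dense by unique continuation, so $\bC$ is isotropic.

Finally, let $n=3$. Isotropy means that the curvature ellipse of $\Gamma\subset S^4$ is a circle at each point. The normal curvature then satisfies $|K^\perp|=\frac12|\II|^2$. By the Codazzi equations, the $(2,0)$-part of $\II$ is holomorphic, so $\II$ has isolated zeros unless it vanishes identically. Thus $K^\perp$ does not change sign. Its integral is $2\pi$ times the normal Euler number, which is zero for an embedded oriented surface in $S^4$. Therefore $\Gamma$ is a great sphere. Its Dirac eigenvalues have modulus at least one, contradicting our assumption.
\end{proof}

\appendix
\section{Approximation of minimising cones}

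Corollary \ref{Minimising} follows from Theorem \ref{Gap} and the proposition below. We use \cite[Theorem 1.2]{PPS} in the following form, where $\mathbf J=d(A+\Im(\bar u\nabla u))$ is viewed as an $n$-current. On a closed manifold, the Jacobians of smooth pairs with $|u|\leq1$ and bounded energy subconverge to $2\pi T$, where $T$ is an integral cycle and $2\pi\mathbb M(T)\leq\liminf E_\e$. Conversely, each integral cycle dual to the first Chern class is obtained from a family of smooth pairs with $E_\e\to2\pi\mathbb M(T)$.

\begin{proposition}
Every regular area-minimising cone $\bC$ is the limit, in the sense of Theorem \ref{Gap}, of stable critical points in $B_1$.
\end{proposition}

\begin{proof}
Place $B_3$ in a flat torus. Close up $\bC\cap B_2$ by an integral current in $\partial B_2$, obtaining a null-homologous cycle $T_0$. Take a family of pairs that recovers $T_0$ as above. For each $\e$, minimise $E_\e$ among smooth pairs that agree with this family outside $B_1$. By truncation we may assume $|u|\leq1$. In the Coulomb gauge on $B_1$, a minimising sequence converges weakly in $H^1(B_1)$ to a pair $(u_\e,A_\e)$ that minimises under compactly supported perturbations. This pair is smooth and stable in $B_1$.

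Choose an element $(u'_\e,A'_\e)$ so far along the minimising sequence that its energy exceeds the infimum by $o(1)$, and its Jacobian differs from that of $(u_\e,A_\e)$ by $o(1)$ in distributions on $B_1$. Along a subsequence, these Jacobians converge to $2\pi T$, where $T=T_0$ outside $\overline{B_1}$ and $\mathbb M(T)\leq\mathbb M(T_0)$.

The current $\widetilde T=\bC+T-T_0$ is then area-minimising and equals $\bC$ outside $\overline{B_1}$. By Almgren's theorem \cite{Almgren}, it is real analytic away from a closed set of dimension at most $n-2$. Such a set does not disconnect $\bC^*$, so analytic continuation gives $\bC\subset\spt\widetilde T$. The mass bound and the constancy theorem now give $\widetilde T=\bC$, that is, $T=T_0$.

The pointwise bound $|\mathbf J|\leq\e^2e$ and the convergence of the total energy show that the energy measures of $(u'_\e,A'_\e)$ converge to $2\pi\|T_0\|$. In particular, $\limsup E_\e(u_\e,A_\e;B_1)\leq2\pi\mathcal H^n(\bC\cap B_1)$. The same pointwise bound, applied to $(u_\e,A_\e)$, shows that every limit of its energy measures is at least $2\pi\mathcal H^n|_{\bC}$ in $B_1$. These measures therefore converge to $2\pi\mathcal H^n|_{\bC}$.
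\end{proof}

\end{document}
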